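\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\diam}{diam}
\allowdisplaybreaks

\title{Slow species in the multitype contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two species which compete for the vacant sites of $\Z^d$. They disperse in the same way, but have different birth rates $\beta_i$ and death rates $\delta_i$. Neuhauser conjectured in 1992 that the species with the larger ratio $\beta_i/\delta_i$ excludes the other. We show that this is false in every dimension, and for the nearest neighbour model in every dimension $d\ge2$: the longer-lived species can drive out a competitor whose ratio is strictly larger. For large birth rates and nearly equal death rates, we locate the boundary between the two outcomes to leading order, with an explicit constant. The proof treats the two species as tracers in a single contact process.
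\end{abstract}

\section{Introduction and main results}

When two species compete for space and for nothing else, which of them wins? In a well-mixed population the answer is classical. If species $i$ gives birth onto vacant space at rate $\beta_i$ and dies at rate $\delta_i$, then the densities solve
\[
\frac{du_i}{dt}=u_i\big(\beta_i(1-u_1-u_2)-\delta_i\big),\qquad i=1,2,
\]
and the winner is the species with the larger ratio $\beta_i/\delta_i$, provided that this ratio exceeds one. The pace at which a species lives has no effect on the outcome.

This article concerns the same question for the multitype contact process, the basic stochastic model of competition for space. It has been conjectured that the answer is the same. We shall see that it is not, because there is a small advantage to living slowly.

We first describe earlier work. The model is defined in Section~\ref{subsec:model}, and our results are stated in Section~\ref{subsec:results}.

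\subsection*{Equal death rates}

Neuhauser~\cite{Neu} introduced the multitype contact process as a two-species version of the contact process of Harris~\cite{Har}. She proved that if $\delta_1=\delta_2$ and the birth rates are supercritical, then the species with the larger birth rate takes over from translation invariant initial conditions. If the birth rates are also equal, then the species cluster in dimensions one and two, and can coexist in higher dimensions. For equal death rates and unequal birth rates, Mountford, Barrios Pantoja and Valesin~\cite{MBV} later proved a complete convergence theorem. These proofs trace a hierarchy of potential ancestors backwards in time, and rely on each death event acting on both species alike.

\subsection*{Unequal death rates: Neuhauser's conjecture}

Neuhauser conjectured that, in general, the species with the larger value of $\beta_i/\delta_i$ wins. The conjecture is Problem~1 in Durrett's survey~\cite{Dur}, where it is posed for any dispersal distribution shared by the two species. Monotonicity in the parameters confirms it in some cases with $\delta_1\ne\delta_2$; see Stover~\cite{Sto}. To our knowledge, there has been no proof and no counterexample in the remaining cases.

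The case of equal ratios and unequal death rates is called \emph{quasi-neutral}. For well-mixed populations, Parsons and Quince~\cite{PQ} found that demographic noise then favours the slower type, through an effect which vanishes as the population size grows. De Oliveira and Dickman~\cite{dOD} observed an advantage for the slower species in simulations of the quasi-neutral contact process on finite lattices. Effects of this kind in finite systems do not contradict the conjecture. The advantage that we find is present on the infinite lattice, and is enough to overcome a deficit in the ratio.

\subsection*{Tracers}

Our method comes from the study of expanding populations. Hallatschek and Nelson~\cite{HN}, and then Durrett and Fan~\cite{DF}, marked part of a population with a neutral label, or \emph{tracer}. The tracer obeys a linear equation in the environment formed by the whole population. Etheridge and Penington~\cite{EP} used tracers to find the genealogy of a bistable wave. They showed that ancestral lineages are seldom found where the population is sparse, and that lineages equilibrate with their surroundings much faster than they coalesce. The slow dynamics is then governed by one constant, which is an average over a pair of lineages.

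We use the same scheme to compute a selection coefficient in place of a coalescence rate. When the two species have the same rates, each of them is a tracer in a single contact process, and we perturb about this case. Expressing weak selection in terms of neutral lineages is also the principle behind voter model perturbations~\cite{CDP}. We do not use results from that theory.

\subsection{Definition of the model}\label{subsec:model}

Take $d\ge1$ and a finite set $\cN\subset\Z^d\setminus\{0\}$ which generates $\Z^d$ and satisfies $\cN=-\cN$. Write $x\sim y$ if $y-x\in\cN$. Distances, and in particular $|x|$, refer to this graph. We assume that
\begin{equation}\label{eq:A}
\text{there are no $x,y,z$ with }x\sim y\sim z\sim x. \tag{A}
\end{equation}
This holds for the nearest neighbour lattice in every dimension, and for $\cN=\{\pm1,\pm3\}$ when $d=1$. Let
\[
n=|\cN|,\qquad k=1/n,\qquad K(x,y)=k\1_{x\sim y},\qquad K(x,S)=\sum_{y\in S}K(x,y).
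\]
The multitype contact process $(\xi_t)_{t\ge0}$ takes values in $\{0,1,2\}^{\Z^d}$, where $0$ stands for a vacant site. For $i=1,2$, the state at $x$ changes
\[
i\to0\ \text{ at rate }\delta_i,\qquad\qquad 0\to i\ \text{ at rate }\beta_i\sum_yK(x,y)\1_{\xi_t(y)=i}.
\]
We say that \emph{type $i$ wins} if the following two statements hold for every translation invariant initial law under which type $i$ is almost surely present.
\begin{enumerate}
\item Almost surely, each site is occupied by the other type only during a bounded set of times.
\item $\liminf_{t\to\infty}\P(\xi_t(0)=i)\ge1/2$.
\end{enumerate}

\subsection{Main results}\label{subsec:results}

We write the rates as
\begin{equation}\label{eq:rates}
\delta_1=1,\qquad \beta_1=\lambda,\qquad \delta_2=1+\eps,\qquad \frac{\beta_2}{\delta_2}=\lambda+\frac{\alpha\eps}{\lambda}.
\end{equation}
For $\eps>0$, type 1 is the slower species, and the conjecture predicts that the winner changes at $\alpha=0$. Our main result says that, for large $\lambda$, it changes near
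\begin{equation}\label{eq:alphan}
\alpha_n=\frac{2(n-2)}{(n-1)^2(3n-4)}=\frac{2k^2(1-2k)}{(1-k)^2(3-4k)}.
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that~\eqref{eq:A} holds, and let $I\subset\R\setminus\{\alpha_n\}$ be compact. There exists $\lambda_0<\infty$ such that for $\lambda\ge\lambda_0$, $0<\eps\le\lambda^{-4}$ and $\alpha\in I$, type $1$ wins if $\alpha<\alpha_n$, and type $2$ wins if $\alpha>\alpha_n$.
\end{theorem}

For example, $\alpha_4=1/18$ for the square lattice. Taking $I=[\alpha_n/3,2\alpha_n/3]$ and allowing a linear time change gives the following.

\begin{cor}\label{cor:false}
Suppose that~\eqref{eq:A} holds and $n\ge4$. There is a non-empty open set of parameters for which each type is supercritical on its own and $\beta_2/\delta_2>\beta_1/\delta_1$, but type $1$ wins. In particular, Neuhauser's conjecture fails for the nearest neighbour model on $\Z^d$ for every $d\ge2$, and on $\Z$ with $\cN=\{\pm1,\pm3\}$.
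\end{cor}

Since $\alpha_2=0$, the theorem gives no counterexample for the nearest neighbour model on $\Z$, and we do not decide that case. Nor do we treat neighbourhoods which contain triangles.

\subsection{Strategy of the proof}

For large $\lambda$, vacancies are rare and are filled quickly. We follow two families of observables. The first records one individual of type 1 together with a set $S$ of vacant sites. The second records one individual of each type together with $S$. When $\eps=0$, each family satisfies a closed linear system, the tracer equations for one lineage and for two lineages. When $\eps\ne0$, the second family appears as a source in the equations for the first.

The vacancies around the lineages relax at a rate of order $\lambda$. We can therefore solve both systems in powers of $1/\lambda$, in terms of the density of adjacent pairs of different types. The result is that type 1 gains at rate approximately
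\begin{equation}\label{eq:heur}
\eps(\alpha_n-\alpha)\lambda^{-2}\times(\text{density of adjacent pairs of different types}).
\end{equation}
The terms of orders $\eps$ and $\eps\lambda^{-1}$ cancel. The term $\alpha_n$ appears only when sets of three vacant sites are taken into account.

Since we need~\eqref{eq:heur} over an infinite time horizon, its errors must be small \emph{relative to} the density of such pairs, however small that density becomes. The density of type 1 is at most one, so~\eqref{eq:heur} then shows that the types are in contact for only a finite expected time per site. It follows that all sites settle on a common type, and ergodicity identifies that type.

In Section~\ref{sec:main}, we state two propositions and deduce Theorem~\ref{thm:main} from them. In Section~\ref{sec:vacant}, we show that lineages are unlikely to be near large vacant sets. We expand the tracer equations in Section~\ref{sec:tracer}, and compute $\alpha_n$ in Section~\ref{sec:drift}.

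\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

From now on, the rates are given by~\eqref{eq:rates}, with $\alpha$ in a fixed bounded set and $|\eps|\le2\lambda^{-4}$. We allow $\eps$ to be negative. The constants $C$, and those in $O(\cdot)$, depend only on $\cN$ and the bound on $|\alpha|$. We always take $\lambda$ sufficiently large, depending on the same quantities.

We construct the process from independent Poisson processes of \emph{marks} on the time line $\R$.
\begin{itemize}
\item At each site, death marks occur at rate $2$, with independent labels uniform on $[0,2]$. A death mark kills an individual of type $i$ if its label is at most $\delta_i$.
\item Arrows from $y$ to $x$ occur at rate $2\lambda K(x,y)$, with independent labels uniform on $[0,2\lambda]$. An individual of type $i$ at $y$ gives birth onto $x$ if $x$ is vacant and the label is at most $\beta_i$.
\end{itemize}
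An arrow is \emph{safe} if its label is at most $\lambda/2$; both types use safe arrows. A mark is \emph{exceptional} if its label lies between the thresholds of the two types. Given the positions of all the marks, and given which arrows are safe, each mark is exceptional with probability at most $2|\eps|$. Each mark acts monotonically for the order $2<0<1$, so the construction preserves this order.

Except in the proof of Theorem~\ref{thm:main}, we assume that
\begin{equation}\label{eq:B}
\text{$\xi_0$ has no vacant sites, and its law is invariant under translations and under $x\mapsto-x$.}\tag{B}
\end{equation}
Let $p=\P(\xi_0(0)=1)$. Write $a_x$, $b_x$ and $v_x$ for the indicators that $x$ has type 1, has type 2 and is vacant, and let $v_S=\prod_{x\in S}v_x$. Sets $S$ are always finite, and we omit braces from singletons. Fix $\theta>0$, and for a function $F$ of the configuration let
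\[
\la F\ra=\int_0^\infty e^{-\theta t}\,\E[F(\xi_t)]\,dt.
\]
No constant will depend on $\theta$ or on the initial law. Define
\begin{equation}\label{eq:GH}
G_S(u)=\la a_uv_S\ra,\qquad H_S(u,w)=\la a_ub_wv_S\ra,\qquad g(z)=H_\emptyset(0,z).
\end{equation}
These vanish if $u\in S$, and $H_S(u,w)$ also vanishes if $w\in S$ or $w=u$. By~\eqref{eq:B}, $g(z)=g(-z)$. Let
\[
\rho=\theta\la a_0\ra\in[0,1],\qquad D=\sum_zK(0,z)g(z).
\]
Thus $\rho$ is the time-averaged density of type 1, and $D$ measures the total contact between the types. In any estimate, $\Delta$ denotes the diameter of the set of sites which appear as arguments or subscripts, or $1$ if that is larger.

The first proposition controls vacancies relative to $D$. It will be proved in Section~\ref{sec:vacant}.

\begin{prop}\label{prop:vacant}
For all $S$, $u$ and $w$, we have $H_S(u,w)\le C\Delta\lambda^{-|S|/3}D$. Moreover, $\P(\xi_t(0)=0)\le\lambda^{-1/3}$ for all $t\ge0$.
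\end{prop}

The second is the precise form of~\eqref{eq:heur}. It will be proved in Section~\ref{sec:drift}.

\begin{prop}\label{prop:drift}
We have
\[
\rho-p=\eps(\alpha_n-\alpha)\lambda^{-2}D+O\big(|\eps|\lambda^{-3}D+|\eps|p+\rho\big).
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that type 1 wins whenever $\eps(\alpha_n-\alpha)>0$, with $|\alpha_n-\alpha|$ bounded away from zero and $\lambda$ large. This covers the case $\alpha<\alpha_n$ of the theorem. For the case $\alpha>\alpha_n$, exchange the types and divide all rates by $1+\eps$. The new rates have the form~\eqref{eq:rates} with
\[
\lambda'=\lambda+\alpha\eps/\lambda,\qquad \eps'=-\eps/(1+\eps),\qquad \alpha'=\alpha(1+\eps)\lambda'/\lambda .
\]
For large $\lambda$ we have $|\eps'|\le2(\lambda')^{-4}$, $\eps'<0$ and $\alpha'-\alpha_n\ge(\alpha-\alpha_n)/2$, so the same statement applies.

By monotonicity, we may replace all initial vacancies by individuals of type 2. By ergodic decomposition, we may then assume that the initial law is ergodic, with $p>0$. Apply the two propositions to the equal mixture of this law and its reflection. The mixture has the same values of $p$, $\rho$ and $\P(\xi_t(0)=0)$, and upper bounds on $H$ transfer to the original law at the cost of a factor of two.

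For large $\lambda$, Proposition~\ref{prop:drift} gives
\begin{equation}\label{eq:key}
\tfrac12p+\tfrac12|\eps(\alpha_n-\alpha)|\lambda^{-2}D\le C\rho\le C\qquad\text{for all }\theta>0.
\end{equation}
Hence $D$ stays bounded as $\theta\downarrow0$. By Proposition~\ref{prop:vacant} and monotone convergence, there exists $C'<\infty$, depending on all the parameters, such that
\begin{equation}\label{eq:integrable}
\int_0^\infty\E[a_ub_wv_S(\xi_t)]\,dt\le C'\Delta\lambda^{-|S|/3}\qquad\text{for all }S,u,w.
\end{equation}

We now combine a bound on the number of flips with ergodicity, as is often done for zero-temperature spin systems (see~\cite{NNS}). List $\Z^d$ as $z_1=0,z_2,\ldots$ in order of distance from $0$, so that $|z_j|<j$. Define the \emph{colour} $c_t(x)$ to be the type of the first occupied site among $x+z_1,x+z_2,\ldots$. On a bounded time interval, $c_t(x)$ depends on only finitely many sites, because some site has no death mark in that interval.

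The colour of $0$ can change in two ways. The first occupied site $z_i$ may die while the second occupied site $z_j$ has the other type. Or, when $z_j$ is the first occupied site, an individual of the other type may give birth onto some $z_i$ with $i<j$. For each $j$, the total rate of these events is at most $C\lambda$ times a sum of at most $Cj$ terms $a_ub_wv_S$, each with $|S|\ge j-2$ and $\Delta\le2j$. By~\eqref{eq:integrable}, the expected number of changes is finite. So each $c_t(x)$ is eventually equal to a limit $c_\infty(x)$.

Suppose that $x\sim y$ and $c_t(x)\ne c_t(y)$. Let $x+z_i$ and $y+z_j$ be the sites which determine these colours. They have different types, and the set of sites which precede them in the two lists is vacant and has size at least $\max(i,j)-1$. Summing~\eqref{eq:integrable} over $i$ and $j$ gives $\int_0^\infty\P(c_t(x)\ne c_t(y))\,dt<\infty$. Therefore, almost surely, $c_\infty(x)$ does not depend on $x$.

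This common colour is a translation invariant function of $\xi_0$ and the marks. The law of $\xi_0$ is ergodic, and the marks are independent of $\xi_0$ and mixing, so the colour is deterministic. An occupied site has its own type as its colour. If the common colour were 2, we would therefore have $\rho\to0$ as $\theta\downarrow0$, which contradicts~\eqref{eq:key}. So the colour is 1, and each site is eventually free of type 2. Finally, $\liminf_t\P(\xi_t(0)=1)\ge1-\lambda^{-1/3}$ by Proposition~\ref{prop:vacant}.
\end{proof}

\section{Lineages avoid large vacant sets}\label{sec:vacant}

In this section, we prove Proposition~\ref{prop:vacant} and a corresponding estimate for one lineage. We use the following result of Holley and Liggett~\cite{HL}; see also~\cite[Section~VI.1]{Lig}.

\begin{lemma}[Holley and Liggett]\label{lem:HL}
Let $b\ge2$. Consider the stationary renewal process on $\Z$ whose gaps exceed $j$ with probability $\frac{(2j)!}{j!(j+1)!}(2b)^{-j}$, for $j\ge0$. Let $f_1(S)$ be the probability that it has no point in $S$. Then for every finite $S\subset\Z$,
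\[
\sum_{x\in S}\big(f_1(S\setminus x)-f_1(S)\big)+b\sum_{x\in S,\ z\notin S,\ |z-x|=1}\big(f_1(S\cup z)-f_1(S)\big)\le0.
\]
\end{lemma}

The ratio of consecutive Catalan numbers is at most $4$. Conditioning on the renewal process to the left of $z$ therefore gives
\begin{equation}\label{eq:hazard}
f_1(S\cup z)\le(2/b)f_1(S)\qquad\text{if $z$ is to the right of all points of $S$.}
\end{equation}

Fix a time $t$, a set $S\ne\emptyset$, and a set $U\supseteq S$ with $|U\setminus S|\le2$. We follow two sets backwards in time.

Let $S_s$ be the set of $y$ such that some path from $(y,t-s)$ to $S\times\{t\}$ uses only safe arrows and meets no death mark, whatever its label. Then $(S_s)_{s\ge0}$ is a contact process with death rate $2$ and birth rate $\lambda k/2$ along each edge. Let $\tau$ be its extinction time. Occupancy is transmitted along such paths, and $\xi_0$ has no vacancies, so
\begin{equation}\label{eq:tau}
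v_S(\xi_t)=0\qquad\text{unless }\tau\le t.
\end{equation}

Let $\Lambda_s$ be defined in the same way from $U$, but using all arrows and ignoring death marks. Let $M_s$ count the death marks on $\Lambda_r$, and the arrows into $\Lambda_r$, at times $t-r$ with $r\le s$. On $\{\tau<\infty\}$, put
\[
Z=|U|+M_\tau+\lambda\tau .
\]
Then $|\Lambda_\tau|\le Z$ and $\diam\Lambda_\tau\le3\Delta Z$, where $\Delta=\max(1,\diam U)$.

On $\{\tau\le t\}$, write $\xi^*=\xi_{(t-\tau)-}$. The values of $\xi_t$ on $U$ are determined by the values of $\xi^*$ on $\Lambda_\tau$ and by the $M_\tau$ marks. Let $\omega$ denote the marks in $[t-\tau,t]$, with times measured from $t$. Since $\tau$ is a stopping time for the marks read backwards, the earlier marks form a Poisson process which is independent of $\omega$. Hence for any $\Psi\ge0$,
\begin{equation}\label{eq:lookback}
\int_0^\infty e^{-\theta t}\,\E[\Psi(\xi^*,\omega);\tau\le t]\,dt=\E\big[e^{-\theta\tau}\la\Psi(\cdot,\omega)\ra;\tau<\infty\big].
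\end{equation}

\begin{lemma}\label{lem:Z}
For all such $S$ and $U$, we have $\E[Z^4;\tau<\infty]\le\lambda^{-2|S|/5}$.
\end{lemma}

\begin{proof}
Fix $e\in\cN$, and partition $\Z^d$ into the lines $x+\Z e$. Take $b=\lambda k/8$, and let $f(S)$ be the product over the lines of $f_1$, applied to the part of $S$ on each line. By~\eqref{eq:hazard}, $f(S)\le(16n/\lambda)^{|S|}$.

We apply the generator of $(S_s)$ to $f$. By Lemma~\ref{lem:HL}, the deaths, together with births at rate $2b$ along the lines, make a non-positive contribution. Every other birth can only decrease $f$. If $S\neq\emptyset$, these other births include one, of rate $\lambda k/4$, just beyond the last point of $S$ on some line. By~\eqref{eq:hazard}, this birth at least halves $f$. So $e^{\lambda k(s\wedge\tau)/8}f(S_{s\wedge\tau})$ is a supermartingale. Since $f(\emptyset)=1$,
\[
\P(j/\lambda\le\tau<\infty)\le e^{-kj/8}(16n/\lambda)^{|S|}\qquad\text{for }j\ge0.
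\]
Counting chains of arrows shows that $\Lambda_s$ reaches distance $r$ from $U$ with probability at most $|U|(2\lambda s)^r/r!$. If it does not, then $M_s$ is bounded by a Poisson variable with mean $C|U|r^d\lambda s$. It follows that $\E[M_s^8]\le C(|U|(1+\lambda s))^C$. Decomposing according to $\lfloor\lambda\tau\rfloor$ and using the Cauchy--Schwarz inequality, we obtain
\[
\E[Z^4;\tau<\infty]\le C|U|^C(16n/\lambda)^{|S|/2}.
\]
As $|U|\le|S|+2$, the result follows for large $\lambda$, uniformly in $S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vacant}]
The second statement follows from~\eqref{eq:tau} and Lemma~\ref{lem:Z} with $S=\{0\}$.

Let $\|g\|=\sup_{z\ne0}g(z)/|z|$, which is at most $1/\theta$. Take $S\ne\emptyset$ and $U=S\cup\{u,w\}$. If $a_ub_wv_S(\xi_t)=1$, then $\tau\le t$ and $\xi^*$ has both types in $\Lambda_\tau$. By~\eqref{eq:lookback} and Lemma~\ref{lem:Z},
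\begin{equation}\label{eq:Hcrude}
H_S(u,w)\le\E\Big[\sum_{u',w'\in\Lambda_\tau}g(w'-u');\tau<\infty\Big]\le3\Delta\lambda^{-2|S|/5}\|g\|.
\end{equation}
Now take a shortest path from $0$ to $z$. If $a_0b_z=1$, then the path contains a site of type 1 and a later site of type 2 which are separated only by $\ell\ge0$ vacant sites. By~\eqref{eq:Hcrude},
\[
g(z)\le|z|\Big(nD+3\|g\|\sum_{\ell\ge1}(\ell+1)\lambda^{-2\ell/5}\Big).
\]
For large $\lambda$ this gives $\|g\|\le2nD$, which completes the proof.
\end{proof}

We turn to a single lineage. Let $q_S(u)$ be the probability that $u$ is occupied and $S$ is vacant, under the upper invariant measure of the contact process of type 1 alone. The number $q_\emptyset$ does not depend on $u$, and is at least $1/2$ by~\eqref{eq:tau} and Lemma~\ref{lem:Z}. Define
\[
X_S(u)=G_S(u)-\frac{q_S(u)}{q_\emptyset}\la a_0\ra ,
\]
so that $X_\emptyset=0$. This measures how far the surroundings of an individual of type 1 are from neutral equilibrium.

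\begin{lemma}\label{lem:Xcrude}
For all $S$ and $u$, we have $|X_S(u)|\le C\Delta\lambda^{-|S|/3}(|\eps|D+\rho)$.
\end{lemma}

\begin{proof}
Take $S\ne\emptyset$, $u\notin S$ and $U=S\cup u$. On $\{\tau\le t\}$, let $\xi'$ be the configuration at time $t$ obtained from $\xi^*$ when both types use the thresholds of type 1.

For these neutral dynamics we use Neuhauser's hierarchy of ancestors~\cite{Neu}. Start with the list $(u)$, and read backwards the marks which are effective for type 1. A death mark at a listed site deletes that site. An arrow from $y$ to a listed site $x$ inserts $y$ just after $x$, and only the first occurrence of each site is kept. This produces a list $u_1,\ldots,u_r\in\Lambda_\tau$, possibly empty. By induction on the number of marks, $\xi'(u)$ is the type of the first site in the list which is occupied in $\xi^*$, and is $0$ if there is no such site.

Let $S'$ be the union of the corresponding lists for the sites of $S$, and let $U_i=S'\cup\{u_1,\ldots,u_{i-1}\}$. Then
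\begin{equation}\label{eq:hierarchy}
a_uv_S(\xi')=\sum_{i=1}^r a_{u_i}v_{U_i}(\xi^*).
\end{equation}
Apply this and~\eqref{eq:tau} to the process started with type 1 everywhere, and let $t\to\infty$. This gives
\begin{equation}\label{eq:qhier}
q_S(u)=\E\Big[\sum_iq_{U_i}(u_i);\tau<\infty\Big].
\end{equation}

The values $a_uv_S(\xi_t)$ and $a_uv_S(\xi')$ can differ only if one of the $M_\tau$ marks is exceptional and $\xi^*$ has both types in $\Lambda_\tau$. Indeed, without type 2 the two evolutions agree, and without type 1 both values are zero. The variables $\tau$, $\Lambda_\tau$ and $M_\tau$ depend on the labels only through which arrows are safe. So by~\eqref{eq:tau}, \eqref{eq:lookback}, \eqref{eq:hierarchy} and Proposition~\ref{prop:vacant},
\[
\Big|G_S(u)-\E\Big[e^{-\theta\tau}\sum_iG_{U_i}(u_i);\tau<\infty\Big]\Big|\le C|\eps|\Delta D\,\E[Z^4;\tau<\infty].
\]
Subtract $\la a_0\ra/q_\emptyset$ times~\eqref{eq:qhier}, and note that $(1-e^{-\theta\tau})G_{U_i}(u_i)\le\tau\rho$. Let $\|X\|=\sup_{S,u}|X_S(u)|/\Delta$, which is at most $3/\theta$. By Lemma~\ref{lem:Z},
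\[
|X_S(u)|\le C\Delta\lambda^{-2|S|/5}\big(\|X\|+|\eps|D+\rho\big).
\]
For large $\lambda$ this implies $\|X\|\le|\eps|D+\rho$, and the result follows.
\end{proof}

\section{The tracer equations}\label{sec:tracer}

Let
\[
\partial S=\sum_{z\notin S}K(z,S)=\sum_{x\in S}\big(1-K(x,S)\big),
\]
which is at least $k$ when $S\ne\emptyset$. For $u\notin S$, and for distinct $u,w\notin S$ respectively, define
\begin{align*}
(\mathcal AY)_S(u)={}&\lambda\sum_{u'}K(u,u')Y_{S\cup u}(u')+\lambda\sum_{z\notin S}K(z,S)Y_{S\cup z}(u)\\
&+\sum_{x\in S}Y_{S\setminus x}(u)-(1+|S|+\lambda\,\partial S)Y_S(u),\\
(\mathcal BY)_S(u,w)={}&\lambda\sum_{u'}K(u,u')Y_{S\cup u}(u',w)+\lambda\sum_{w'}K(w,w')Y_{S\cup w}(u,w')\\
&+\lambda\sum_{z\notin S}K(z,S)Y_{S\cup z}(u,w)+\sum_{x\in S}Y_{S\setminus x}(u,w)-(2+|S|+\lambda\,\partial S)Y_S(u,w).
\end{align*}
These act on families $Y$ which vanish in the same cases as $G$ and $H$. The source in the equation for one lineage will be
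\begin{equation}\label{eq:J}
J_S(u)=\Big(\lambda+\frac{(1+\eps)\alpha}{\lambda}\Big)\sum_wK(w,S)H_S(u,w)-\sum_{x\in S}H_{S\setminus x}(u,x).
\end{equation}
Put
\[
\tilde D=D+\lambda^3(p+\rho),
\]
and write $O_j$ for any quantity bounded in absolute value by $C\Delta\lambda^{-j}\tilde D$.

\begin{lemma}\label{lem:equations}
For $|S|\le11$,
\begin{align}
(\mathcal AX)_S(u)&=\eps J_S(u)+\theta G_S(u)-p\1_{S=\emptyset},\label{eq:one}\\
(\mathcal BH)_S(u,w)&=O_3.\label{eq:two}
\end{align}
\end{lemma}

\begin{proof}
Write the generator as $L=L_0+L'$, where under $L_0$ both types have the rates of type 1. Then $L'$ consists of deaths of type 2 at rate $\eps$, and births of type 2 at rate $\beta_2-\lambda=\eps(\lambda+(1+\eps)\alpha/\lambda)$. For a local function $F$,
\[
\la L_0F\ra=\theta\la F\ra-\E[F(\xi_0)]-\la L'F\ra.
\]
We have
\[
L_0a_u=\lambda v_u\sum_{u'}K(u,u')a_{u'}-a_u,\qquad L_0v_x=1-v_x-\lambda v_x\sum_zK(x,z)(1-v_z),
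\]
and $L_0b_w$ has the same form as $L_0a_u$. Only one site changes at a time, so the product rule holds for functions of distinct sites. Therefore $\la L_0(a_uv_S)\ra=(\mathcal AG)_S(u)$ and $\la L_0(a_ub_wv_S)\ra=(\mathcal BH)_S(u,w)$.

By stationarity $\mathcal Aq=0$, so $\mathcal AG=\mathcal AX$. Also $\la L'(a_uv_S)\ra=-\eps J_S(u)$. This proves~\eqref{eq:one}. For $F=a_ub_wv_S$, we have $\theta\la F\ra\le\rho$ and $\E[F(\xi_0)]\le p$. Each term of $L'F$ is bounded by $C|\eps|\lambda a_ub_{w'}$, with $w'=w$ or $w'\sim w$. By Proposition~\ref{prop:vacant}, $|\la L'F\ra|\le C|\eps|\lambda\Delta D$, which proves~\eqref{eq:two}.
\end{proof}

The next lemma allows us to turn the rough bounds of Section~\ref{sec:vacant} into sharp bounds for small sets.

\begin{lemma}\label{lem:upgrade}
Let $Y$ be a family as above, and suppose that $y_j=\sup_{|S|=j}|Y_S|/\Delta$ is finite for $j\le12$. Suppose that $|(\mathcal AY)_S|$, or $|(\mathcal BY)_S|$, is at most $\Delta r_{|S|}$ for $1\le|S|\le11$. Then
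\[
y_j\le C\Big(\lambda^{-1}y_{j-1}+\lambda^{-1}\max_{j\le i\le11}r_i+y_{12}\Big)\qquad\text{for }1\le j\le11.
\]
\end{lemma}

\begin{proof}
Solving for the last term in the definition of $\mathcal A$ or $\mathcal B$ gives
\[
y_j\le C(\lambda^{-1}y_{j-1}+y_{j+1}+\lambda^{-1}r_j).
\]
Now use downward induction on $j$, starting from $j=11$. At each step, the term $C\lambda^{-1}y_j$ which comes from $y_{j+1}$ can be absorbed into the left hand side.
\end{proof}

We now expand $H$. Let $c(\emptyset)=1$, and define $c(S)$ recursively by
\[
c(S)\,\partial S=\sum_{x\in S}c(S\setminus x).
\]
Then $c(x)=1$ and $c(\{x,y\})=(1-K(x,y))^{-1}$. Write $\kappa=k/(1-k)$ and $Kg(z)=\sum_{z'}K(z,z')g(z')$.

\begin{lemma}\label{lem:expand}
The following estimates hold for $u,w\notin S$.
\begin{align}
H_S(u,w)&=O_{\min(|S|,4)},\label{eq:order}\\
H_S(u,w)&=H_S(w,u)+O_4&&\text{if }|S|\le3,\label{eq:sym}\\
H_S(u,w)&=\lambda^{-|S|}c(S)g(u-w)+O_{|S|+1}&&\text{if }|S|\le3,\label{eq:lead}\\
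\lambda\sum_{w'}K(y,w')H_y(u,w')&=g(u-y)+O_3&&\text{if }u\ne y,\label{eq:balance}\\
Kg(z)&=g(z)+O_1&&\text{if }z\ne0.\label{eq:harm}
\end{align}
Moreover, for distinct $u$, $w$ and $y$,
\begin{equation}\label{eq:second}
H_y(u,w)=\frac{g(u-w)}{\lambda}+\frac{\kappa}{\lambda^2}\Big(g(u-w)-\1_{u\sim y}\,g(w-y)-\1_{w\sim y}\,g(u-y)\Big)+O_3.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:upgrade} to $H$. By Proposition~\ref{prop:vacant}, $y_0\le CD$ and $y_{12}\le C\lambda^{-4}D$, and by~\eqref{eq:two} we can take $r_i=C\lambda^{-3}\tilde D$. This gives~\eqref{eq:order} for $|S|\le4$. The general case follows because $H_S$ is decreasing in $S$.

The family $H_S(u,w)-H_S(w,u)$ also satisfies~\eqref{eq:two}, and it has $y_0=0$ because $g$ is even. So Lemma~\ref{lem:upgrade} gives~\eqref{eq:sym}.

For $1\le|S|\le3$ and $u\neq w$, \eqref{eq:two} and~\eqref{eq:order} give $\lambda\,\partial S\,H_S=\sum_{x\in S}H_{S\setminus x}+O_{|S|}$. Then~\eqref{eq:lead} follows by induction. For $u=w$ it is trivial, since $g(0)=0$.

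With $S=\emptyset$, equation~\eqref{eq:two} reads
\[
\lambda\sum_{u'}K(u,u')H_u(u',y)+\lambda\sum_{w'}K(y,w')H_y(u,w')=2g(u-y)+O_3 .
\]
By~\eqref{eq:B}, the reflection $z\mapsto u+y-z$ shows that the first sum equals $\sum_{w'}K(y,w')H_y(w',u)$. So~\eqref{eq:balance} follows from~\eqref{eq:sym}. Substituting~\eqref{eq:lead} into~\eqref{eq:balance} gives~\eqref{eq:harm}.

Finally, consider~\eqref{eq:two} with $S=\{y\}$. Let $\kappa_u=\kappa\1_{u\sim y}$, so that $c(\{u,y\})=1+\kappa_u$ and $(1+\kappa_u)K(u,y)=\kappa_u$. By~\eqref{eq:lead} and~\eqref{eq:harm}, the first three sums in $\mathcal BH$, including their factors $\lambda$, are equal up to $O_2$ to $\lambda^{-1}$ times
\begin{gather*}
(1+\kappa_u)g(u-w)-\kappa_ug(w-y),\qquad (1+\kappa_w)g(u-w)-\kappa_wg(u-y)\\
\text{and}\qquad(1+\kappa-\kappa_u-\kappa_w)g(u-w)
\end{gather*}
respectively. The remaining terms are $g(u-w)-(3+\lambda)H_y(u,w)$, and $3H_y(u,w)=3\lambda^{-1}g(u-w)+O_2$. Adding these gives~\eqref{eq:second}.
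\end{proof}

For $|S|\le3$ and $u\notin S$, \eqref{eq:harm} implies that
\begin{equation}\label{eq:outer}
\sum_{w\notin S}K(w,S)g(u-w)=\sum_{x\in S}\big(1-K(x,S)\big)g(u-x)+O_1.
\end{equation}
We can now estimate the source $J$, and then the deviation $X$.

\begin{lemma}\label{lem:JX}
For $u\neq y$, and for $u\notin S$ with $|S|\in\{2,3\}$, respectively,
\begin{align}
J_y(u)&=\alpha\lambda^{-2}g(u-y)+O_3,\label{eq:J1}\\
J_S(u)&=\lambda^{1-|S|}\sum_{x\in S}e(S,x)g(u-x)+O_{|S|},\label{eq:J23}
\end{align}
where $e(S,x)=c(S)(1-K(x,S))-c(S\setminus x)$. Moreover,
\begin{equation}\label{eq:Xsharp}
|X_S(u)|\le
\begin{cases}
C\Delta\big(|\eps|\lambda^{-3}\tilde D+\lambda^{-1}\rho\big)&\text{if }|S|\le3,\\
C\Delta\big(|\eps|\lambda^{-4}\tilde D+\lambda^{-1}\rho\big)&\text{if }|S|=4.
\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Equation~\eqref{eq:J1} follows from~\eqref{eq:balance}, and~\eqref{eq:J23} follows from~\eqref{eq:lead} and~\eqref{eq:outer}. If $|S|=2$, then $e(S,x)=0$. Hence $J_S=O_2$ for $1\le|S|\le3$. By~\eqref{eq:order}, $J_S=O_3$ for $4\le|S|\le11$.

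Apply Lemma~\ref{lem:upgrade} to $X$. We have $y_0=0$, and $y_{12}\le C\lambda^{-4}(|\eps|D+\rho)$ by Lemma~\ref{lem:Xcrude}. By~\eqref{eq:one}, we can take $r_i=C(|\eps|\lambda^{-2}\tilde D+\rho)$ for $i\le3$, and $r_i=C(|\eps|\lambda^{-3}\tilde D+\rho)$ for $i\ge4$. This gives~\eqref{eq:Xsharp}.
\end{proof}

\section{Proof of Proposition~\ref{prop:drift}}\label{sec:drift}

An \emph{edge} is a set $\{x,y\}$ with $x\sim y$. A \emph{path} is a set $T=\{x_1,x_0,x_2\}$ with $x_1\sim x_0\sim x_2$ and $x_1\ne x_2$. We call $x_0$ its centre, and $x_1$ and $x_2$ its ends. By~\eqref{eq:A}, the ends are not adjacent. Hence $\partial S=2(1-k)$ for an edge, and for a path
\begin{equation}\label{eq:cpath}
\partial T=3-4k,\qquad c(T)=c_*:=\frac{3-k}{(1-k)(3-4k)}.
\end{equation}
For a translation invariant quantity attached to edges or to paths, $\Av$ denotes its average when $y-x$ is uniform on $\cN$, or when $x_1-x_0$ and $x_2-x_0$ are uniformly chosen distinct elements of $\cN$. Adjoining a uniformly chosen outside neighbour to a uniform edge gives a uniform path, up to translation. All the sets in this section have bounded diameter.

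Let
\[
\bar J(S)=\sum_{u\notin S}K(u,S)J_S(u),\qquad \bar X(S)=\sum_{u\notin S}K(u,S)X_S(u).
\]
Write $\bar J_1$, $\bar J_2$ and $\bar J_3$ for the averages of $\bar J$ over single sites, edges and paths, and define $\bar X_1$, $\bar X_2$ and $\bar X_3$ in the same way. The main step is the following calculation.

\begin{lemma}\label{lem:Jbar}
We have
\[
\bar J_1=\alpha\lambda^{-2}D+O_3,\qquad \bar J_2=-2(1-k)\alpha_n\lambda^{-2}D+O_3,\qquad \bar J_3=O_3.
\]
\end{lemma}

Before proving the lemma, we show that it implies the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
Equation~\eqref{eq:one} with $S=\emptyset$ says that $\rho-p=\lambda\bar X_1$.

Let $\mathcal E=|\eps|\lambda^{-4}\tilde D+\lambda^{-1}\rho$. For $S$ a site, an edge or a path, divide~\eqref{eq:one} by $\lambda$, multiply by $K(u,S)$, and sum over $u\notin S$. By~\eqref{eq:Xsharp}, the terms of $\mathcal AX$ without a factor $\lambda$ contribute $O(\mathcal E)$. The first two sums in $\mathcal AX$ combine, because $K(u,z)+K(u,S)=K(u,S\cup z)$. We obtain
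\[
\partial S\,\bar X(S)=\sum_{z\notin S}K(z,S)\bar X(S\cup z)-\eps\lambda^{-1}\bar J(S)+O(\mathcal E).
\]
When $S$ is a path, the sum on the right is $O(\mathcal E)$ by~\eqref{eq:Xsharp}. Averaging therefore gives, up to errors $O(\mathcal E)$,
\[
\bar X_1=\bar X_2-\frac{\eps\bar J_1}{\lambda},\qquad \bar X_2=\bar X_3-\frac{\eps\bar J_2}{2(1-k)\lambda},\qquad \bar X_3=-\frac{\eps\bar J_3}{(3-4k)\lambda}.
\]
By Lemma~\ref{lem:Jbar}, it follows that $\rho-p=\eps(\alpha_n-\alpha)\lambda^{-2}D+O(\lambda\mathcal E)$. Since $\lambda\mathcal E=|\eps|\lambda^{-3}D+|\eps|(p+\rho)+\rho$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Jbar}]
The first estimate follows from~\eqref{eq:J1}.

\medskip\noindent\emph{Paths.}
Let $g_2=\Av g(x_1-x_2)$. The average of $g$ across an edge is $D$. Since $g(0)=0$, averaging~\eqref{eq:harm} over $z\in\cN$ gives
\begin{equation}\label{eq:g2rough}
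(1-k)g_2=D+O_1.
\end{equation}
Let $x$ be a site of a path $T$. Using~\eqref{eq:harm} and $Kg(0)=D$,
\[
\sum_{u\notin T}K(u,T)g(u-x)=D+\sum_{x'\in T}\big(1-K(x',T)\big)g(x'-x)+O_1.
\]
If $x$ is the centre, then the average of the right hand side is $D+2(1-k)D+O_1$. If $x$ is an end, then it is $D+(1-2k)D+(1-k)g_2+O_1$. So in both cases
\begin{equation}\label{eq:pathavg}
\Av\sum_{u\notin T}K(u,T)g(u-x)=(3-2k)D+O_1.
\end{equation}
The coefficient $e(T,x)$ depends only on whether $x$ is the centre or an end, and $\sum_{x\in T}e(T,x)=0$ by the definition of $c$. Hence~\eqref{eq:J23} and~\eqref{eq:pathavg} give $\bar J_3=O_3$.

\medskip\noindent\emph{Edges.}
Let $S=\{x,y\}$ be an edge. Let $N_x$ and $N_y$ be the sets of neighbours of $x$ and of $y$ outside $S$. They have $n-1$ elements each, and are disjoint by~\eqref{eq:A}. Define
\begin{gather*}
P=\Av\sum_{u\in N_x}kH_y(u,x),\qquad Q=\Av\sum_{u\in N_y}kH_y(u,x),\\
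\bar H=\Av\sum_{u,w\notin S}K(u,S)K(w,S)H_S(u,w).
\end{gather*}
The roles of $x$ and $y$ can be exchanged under $\Av$. So by~\eqref{eq:J} and~\eqref{eq:order},
\begin{equation}\label{eq:J2split}
\bar J_2=\lambda\bar H-2P-2Q+O_3 .
\end{equation}
We will repeatedly use the identity $(1-k)\kappa=k$, which can also be written $k(1-\kappa)+\kappa=2k$.

By~\eqref{eq:sym} and~\eqref{eq:balance}, and by~\eqref{eq:second} and~\eqref{eq:g2rough}, respectively,
\begin{equation}\label{eq:PQ}
Q=\lambda^{-1}D+O_3,\qquad P=(1-k)\lambda^{-1}D-k\kappa\lambda^{-2}D+O_3.
\end{equation}
On the other hand, \eqref{eq:second} gives $Q=(1-k)\lambda^{-1}g_2+k\lambda^{-2}(g_2-2D)+O_3$. Comparing the two expressions for $Q$ improves~\eqref{eq:g2rough} to
\begin{equation}\label{eq:g2}
(1-k)g_2=D+k(1-\kappa)\lambda^{-1}D+O_2.
\end{equation}

It remains to find $\bar H$. Multiply~\eqref{eq:two} by $K(u,S)K(w,S)$, sum over distinct $u,w\notin S$, and average. This gives
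\begin{equation}\label{eq:Hbar}
\big(4+2(1-k)\lambda\big)\bar H=2R+\lambda W+O_3,
\end{equation}
where, writing $T=S\cup z$,
\begin{align*}
R&=\Av\sum_{u,w\notin S}K(u,S)K(w,S)H_y(u,w),\\
W&=\Av\sum_{z\notin S}K(z,S)\sum_{u,w\notin T}\big(K(u,T)K(w,T)-K(u,z)K(w,z)\big)H_T(u,w).
\end{align*}
Here $W$ collects the first three sums in $\mathcal BH$.

We split $R$ according to the positions of $u$ and $w$. By~\eqref{eq:balance}, for $u\notin S$,
\[
\sum_{w\in N_y}kH_y(u,w)=\lambda^{-1}g(u-y)-kH_y(u,x)+O_4.
\]
Together with~\eqref{eq:sym} and~\eqref{eq:second}, this gives the following contributions, up to $O_3$:
\[
\begin{array}{ll}
u,w\in N_y: & (1-k)\lambda^{-1}D-kQ,\\[2pt]
\text{one in $N_x$ and one in $N_y$}: & 2\big((1-k)\lambda^{-1}g_2-kP\big),\\[2pt]
u,w\in N_x: & (1-k)(1-2k)(\lambda^{-1}+\kappa\lambda^{-2})g_2.
\end{array}
\]
Substitute~\eqref{eq:PQ} and~\eqref{eq:g2}. The coefficient of $\lambda^{-1}D$ is $(1-2k)+2(1-k+k^2)+(1-2k)$. The coefficient of $\lambda^{-2}D$ is $2\big(k(1-\kappa)+k^2\kappa\big)+(1-2k)\big(k(1-\kappa)+\kappa\big)$. Hence
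\begin{equation}\label{eq:R}
R=2(1-k)(2-k)\lambda^{-1}D+(4k-6k^2)\lambda^{-2}D+O_3.
\end{equation}

In $W$, the set $T$ is a path with end $z$, and $H_T(u,w)=c_*\lambda^{-3}g(u-w)+O_4$ by~\eqref{eq:lead}. By~\eqref{eq:outer} and~\eqref{eq:pathavg}, and by~\eqref{eq:g2rough}, respectively,
\begin{align*}
\Av\sum_{u,w\notin T}K(u,T)K(w,T)g(u-w)&=(3-4k)(3-2k)D+O_1,\\
\Av\sum_{u,w\notin T}K(u,z)K(w,z)g(u-w)&=(1-k)(1-2k)g_2=(1-2k)D+O_1.
\end{align*}
The difference is $8(1-k)^2D+O_1$, and $\sum_{z\notin S}K(z,S)=2(1-k)$. Therefore
\begin{equation}\label{eq:W}
\lambda W=16c_*(1-k)^3\lambda^{-2}D+O_3.
\end{equation}

The leading order of~\eqref{eq:Hbar} gives $\bar H=2(2-k)\lambda^{-2}D+O_3$. Use this in the term $4\bar H$, and note that $c_*(1-k)^2=1+k^2/(3-4k)$ by~\eqref{eq:cpath}. Then~\eqref{eq:Hbar}, \eqref{eq:R} and~\eqref{eq:W} give
\begin{align*}
\lambda\bar H&=\frac{2(2-k)D}{\lambda}+\frac{8k-12k^2+16c_*(1-k)^3-8(2-k)}{2(1-k)}\,\frac{D}{\lambda^2}+O_3\\
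&=\frac{2(2-k)D}{\lambda}+\Big(\frac{8k^2}{3-4k}-\frac{6k^2}{1-k}\Big)\frac{D}{\lambda^2}+O_3.
\end{align*}
By~\eqref{eq:PQ}, $2P+2Q=2(2-k)\lambda^{-1}D-2k^2(1-k)^{-1}\lambda^{-2}D+O_3$. So the terms of order $\lambda^{-1}$ in~\eqref{eq:J2split} cancel, leaving
\[
\bar J_2=\Big(\frac{8k^2}{3-4k}-\frac{4k^2}{1-k}\Big)\frac{D}{\lambda^2}+O_3=-\frac{4k^2(1-2k)}{(1-k)(3-4k)}\,\frac{D}{\lambda^2}+O_3 .
\]
By~\eqref{eq:alphan}, this is the required estimate.
\end{proof}

\end{document}
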